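\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbf N}

\begin{document}

\begin{center}
\textbf{\Large The Ramsey property implies neither the Baire property nor measurability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\textbf{\small Abstract}
\end{center}

\begin{center}
{\small Relative to an inaccessible cardinal, it is consistent with $ZF+DC$ that all sets of reals have the Ramsey property while some uncountable set of reals lacks the Baire property, is not Lebesgue measurable and has no perfect subset. In our model, Milliken's theorem holds for all sets of block sequences in $\bigoplus_{n<\omega}\mathbb F_2$, there are no mad families of sets or of subspaces, and Ramsey uniformization fails. The irregular set is added to Solovay's model by countable approximations that promise to avoid trees of polynomial growth.}
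\end{center}

Mathias proved that no mad family is analytic by means of infinite-dimensional Ramsey theory [Ma]. Horowitz and Shelah [HwSh1] obtained the same conclusion for mad families of subspaces of $\bigoplus_{n<\omega}\mathbb F_2$, using the ultrafilters behind Hindman's theorem. This paper concerns how much regularity such partition principles provide. A set $\mathcal X\subseteq[\omega]^\omega$ has the \emph{Ramsey property} if every infinite $A\subseteq\omega$ has an infinite subset $A'$ with $[A']^\omega\subseteq\mathcal X$ or $[A']^\omega\cap\mathcal X=\emptyset$. In Solovay's model [So], all sets of reals are measurable and have the Baire property and the perfect set property. The Ramsey property holds there too:

\textbf{Theorem ([Ma]):} In Solovay's model, every subset of $[\omega]^\omega$ has the Ramsey property.

See [Yu] for the extension to other topological Ramsey spaces. The Ramsey property for all sets rules out nonprincipal ultrafilters on $\omega$ and Bernstein sets. Schrittesser and T\"ornquist [ST] showed that it rules out mad families in the presence of a uniformization principle. That additional hypothesis has recently been removed:

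\textbf{Theorem ([HLZ]):} $(ZF+DC)$ If all sets have the Ramsey property, then there are no mad families, no maximal independent families, no Vitali sets and no Hamel bases.

So the Ramsey property eliminates the usual sources of sets that are nonmeasurable or lack the Baire property. This leads to the following problem.

\textbf{Question:} Assume $ZF+DC$ and that all sets have the Ramsey property. Must all sets of reals have the Baire property? Must they be measurable, or have the perfect set property?

On the second projective level, Judah and Shelah [JuSh] separated the Ramsey property from measure and category. For the class of all sets, Shelah separated measure and category from each other [Sh1], [Sh2], and Laguzzi [La] separated Silver measurability from Lebesgue measurability. Horowitz and Shelah showed that measurability of all sets is compatible with a mad family [HwSh3]. They also showed that the absence of mad families is compatible with a non-meager filter [HwSh2], but such a filter gives a set without the Ramsey property. We know of no earlier model in which all sets have the Ramsey property and the Baire property fails.

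We answer all three parts of the question negatively with a single set. Over the Levy collapse, we add $\Gamma\subseteq2^\omega$ by countable approximations. A condition also lists countably many trees of polynomial growth, which later points of $\Gamma$ must avoid. Suppose that a set in the extension is defined by a formula $\psi(y)$ from $\Gamma$ and a real $z$. By mutual genericity, $\psi(y)$ is decided once all the trees of polynomial growth in $L[z,y]$ have been listed. A fusion argument gives countably many trees of polynomial growth that cover the trees of $L[z,y]$ for all $y$ below a suitable block sequence. Hence one condition decides $\psi(y)$ for all these $y$ at once, and Milliken's theorem makes the decision constant.

The amalgamation of mutually generic conditions over Solovay's model is the method of balanced forcing of Larson and Zapletal [LZ], and our poset is of the kind used to add a Luzin set. The idea of building an irregular set from reals that escape a covering property goes back to [Sh2], and is also used in [La]. Our covering lemma is a form of the Laver property. The argument excluding mad families of subspaces is adapted from [HwSh1].

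\textbf{Definition 1:} a. Let $E=\bigoplus_{n<\omega}\mathbb F_2$, with basis $(e_n:n<\omega)$. A \emph{block sequence} is an infinite sequence $B=(b_n:n<\omega)$ of nonzero vectors with $\max supp(b_n)<\min supp(b_{n+1})$. Finite block sequences are defined in the same way. The span of $B$ is denoted $\langle B\rangle$. We write $C\leq B$ if $\langle C\rangle\subseteq\langle B\rangle$, and we let $[B]=\{C:C\leq B\}$. The block sequences form a closed subset of $E^\omega$, where $E$ is discrete.

b. A set $\mathcal X$ of block sequences has the \emph{Milliken property} if for every $B$ there is $C\leq B$ with $[C]\subseteq\mathcal X$ or $[C]\cap\mathcal X=\emptyset$.

c. A \emph{mad family of subspaces} is an infinite family of infinite subspaces of $E$ with pairwise finite intersections, such that every infinite subspace has infinite intersection with some member.

d. \emph{Ramsey uniformization} is the following statement. If $R\subseteq[\omega]^\omega\times2^\omega$ has domain $[\omega]^\omega$, then there are an infinite $A$ and a function $F:[A]^\omega\to2^\omega$ whose graph is contained in $R$.

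We shall use Milliken's theorem that all Borel sets have the Milliken property ([Mi], see also [To]).

\textbf{Theorem 2:} If $ZFC$ is consistent with an inaccessible cardinal, then $ZF+DC$ is consistent with the conjunction of the following statements.

a. Every set of block sequences has the Milliken property, and every subset of $[\omega]^\omega$ has the Ramsey property.

b. There is an uncountable $\Gamma\subseteq2^\omega$ that lacks the Baire property, is not Lebesgue measurable and has no perfect subset.

c. There are no mad families of subspaces of $E$ and no mad families on $\omega$.

d. Ramsey uniformization fails.

e. There is no injection of $\omega_1$ into $2^\omega$.

By (a) and (d), the uniformization principle assumed in [ST] does not follow from the Ramsey property. Clause (e) together with $DC$ makes $\omega_1$ inaccessible in $L$, so Theorem 2 is an equiconsistency. We now turn to its proof.

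\textbf{Notation 2A:} a. We assume that the ground model is $L$, that $\kappa$ is inaccessible and that $G$ is generic for $Col(\omega,<\kappa)$. We work in $L[G]$ unless stated otherwise. Hereditarily countable objects are coded by reals. Stronger forcing conditions are smaller.

b. For a real $z$, a set is \emph{$z$-definable} if it is definable in $L[G]$ from $z$ and ordinals. Every member of $L[z]$ is $z$-definable.

c. We use the following standard properties of $L[G]$ ([So]).

$\alpha$. If $Q\in L[z]$ has size $<\kappa$ there, then $\mathcal P(Q)\cap L[z]$ is countable. In particular, if $Q$ is a poset, each of its conditions belongs to an $L[z]$-generic filter.

$\beta$. Every real belongs to a generic extension of $L[z]$ by such a poset.

$\gamma$. For every formula $\theta$ there is a formula $\theta^*$ such that, for all reals $x$ and ordinals $\bar\xi$, $L[G]\models\theta(x,\bar\xi)$ iff $L[x]\models\theta^*(x,\bar\xi,\kappa)$. In particular, a $z$-definable set of reals contained in $L[z]$ belongs to $L[z]$.

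\textbf{Definition 3:} Let $f\in\omega^\omega$ have values $\geq2$, and let $X_f=\prod_{n<\omega}f(n)$.

A. A \emph{tree} is a set of finite initial segments of members of $X_f$ that is closed under initial segments. Its set of infinite branches is denoted $\lim T$. The tree $T$ is \emph{$k$-small} if for every $n$ it has at most $(n+2)^k$ nodes of length $n$. It is \emph{small} if it is $k$-small for some $k$.

B. The conditions of $\PP=\PP_f$ are the pairs $p=(a_p,\mathcal T_p)$ where:

a. $a_p$ is a countable subset of $X_f$.

b. $\mathcal T_p$ is a countable set of small trees.

C. $q\leq p$ iff:

a. $a_p\subseteq a_q$ and $\mathcal T_p\subseteq\mathcal T_q$.

b. $(a_q\setminus a_p)\cap\lim T=\emptyset$ for every $T\in\mathcal T_p$.

For Theorem 2 we take $f$ to be constantly $2$. Other functions will be used only in Theorem 14.

\textbf{Definition 4:} Let $H$ be $\PP$-generic over $L[G]$, let $\Gamma=\bigcup\{a_p:p\in H\}$, and let $\dot\Gamma$ be the canonical name for $\Gamma$. Let $\NN=L(\mathbb R,\Gamma)$, computed in $L[G][H]$.

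\textbf{Observation 5:} $\PP$ is $\sigma$-closed and $\NN\models ZF+DC$. Every member of $\NN$ is definable in $L[G][H]$ from $\Gamma$, a real of $L[G]$ and ordinals.

\textbf{Proof:} The relation $\leq$ is transitive, and the coordinatewise union of a decreasing $\omega$-sequence is a lower bound for it. So no reals are added. The other assertions are the usual properties of $L(\mathbb R,\Gamma)$, for a set of reals $\Gamma$ in a model of $ZFC$. $\square$

\textbf{Observation 6:} The following hold for any $f$.

a. $\Gamma$ has no nonempty perfect subset.

b. Let $Y=\prod_nH_n$, where $\emptyset\neq H_n\subseteq f(n)$ for all $n$ and $|H_n|=2$ for all odd $n$. Then $\Gamma$ meets every Borel $Z\subseteq Y$ that is non-meager in $Y$ or is positive for the product of the uniform measures.

\textbf{Proof:} a. Every nonempty perfect set has a nonempty perfect subset of the form $\lim T$, where $T$ has at most $n+1$ nodes of length $n$. To obtain it, allow at most one binary splitting on each level. By density, some $p\in H$ has $T\in\mathcal T_p$. Then $\Gamma\cap\lim T\subseteq a_p$, which is countable.

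b. A basic open subset of $Y$ given by a node of length $n$ has measure at most $2^{-\lfloor n/2\rfloor}$. So if $T$ is small, the closed set $Y\cap\lim T$ is null, and hence also nowhere dense in $Y$. Given $p$, we may therefore choose $x\in Z$ outside $\bigcup\{\lim T:T\in\mathcal T_p\}$. The condition $(a_p\cup\{x\},\mathcal T_p)$ extends $p$. $\square$

\textbf{Observation 7:} Let $\mathcal Z$ be a nonempty $z$-definable set of reals. In $L[z]$ there are a poset $Q$ of size $<\kappa$ and a $Q$-name $\dot x$ such that $\dot x[g]\in\mathcal Z$ for every $L[z]$-generic $g\subseteq Q$ in $L[G]$.

\textbf{Proof:} By 2A(c)($\gamma$), the statement $x\in\mathcal Z$ is equivalent to a statement of the form $L[z,x]\models\theta^*(z,x,\bar\xi,\kappa)$. Choose $x\in\mathcal Z$. By 2A(c)($\beta$), it is the value of a name $\dot x$ in an extension of $L[z]$ by a poset of size $<\kappa$. Some condition forces that $L[z,\dot x]\models\theta^*(z,\dot x,\bar\xi,\kappa)$. Let $Q$ be the part of the poset below that condition. $\square$

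\textbf{Definition/Observation 8:} Let $p\in\PP_f$, and let $z$ be a real with $f\in L[z]$.

a. $\PP(p,z)$ denotes the set of $r\leq p$ such that no member of $a_r\setminus a_p$ is a branch of a small tree belonging to $L[z]$.

b. Let $Q_0,Q_1\in L[z]$, and let $g_0\times g_1\subseteq Q_0\times Q_1$ be $L[z]$-generic. If $r_l\in\PP(p,z)$ has a code in $L[z][g_l]$ for $l=0,1$, then $r_0$ and $r_1$ are compatible.

\textbf{Proof:} Let $x\in a_{r_0}\setminus a_p$ and $T\in\mathcal T_{r_1}$. We claim that $x\notin\lim T$. Otherwise, take a $Q_0$-name $\dot x$ for $x$, a $Q_1$-name $\dot T$ for $T$, and $(u_0,u_1)\in g_0\times g_1$ forcing $\dot x\in\lim\dot T$. Let
\[
T'=\{s:\text{some }u\leq u_0\text{ forces that }s\text{ is an initial segment of }\dot x\}.
\]
This is a tree in $L[z]$, and $x\in\lim T'$. Suppose that $u$ witnesses $s\in T'$. Then $(u,u_1)$ forces $s\in\dot T$, so $u_1$ alone forces it. Thus $T'\subseteq T$ and $T'$ is small. This contradicts $r_0\in\PP(p,z)$.

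By symmetry, the members of $a_{r_1}\setminus a_p$ avoid the trees in $\mathcal T_{r_0}$. As $a_p\subseteq a_{r_0}\cap a_{r_1}$, the coordinatewise union of $r_0$ and $r_1$ extends both. $\square$

By a \emph{$z$-statement} we mean a statement of the forcing language of $\PP$ whose only parameters are $\dot\Gamma$, reals of $L[z]$ and ordinals.

\textbf{Observation 9:} Suppose that $p$ has a code in $L[z]$ and that $\psi$ is a $z$-statement.

a. There are no $r_0,r_1\in\PP(p,z)$ such that $r_0\Vdash\psi$ and $r_1\Vdash\neg\psi$.

b. The condition $p^z=(a_p,\mathcal T_p\cup\{T\in L[z]:T\text{ is small}\})$ decides $\psi$.

\textbf{Proof:} a. The set of codes of members of $\PP(p,z)$ forcing $\psi$ is $z$-definable, and so is the corresponding set for $\neg\psi$. Suppose that both are nonempty. Apply Observation 7 to each, and take a generic filter for the product of the two posets. By Observation 8, we obtain compatible conditions forcing $\psi$ and $\neg\psi$, which is absurd.

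b. $p^z$ is a condition by 2A(c)($\alpha$), and all its extensions belong to $\PP(p,z)$. Now use (a). $\square$

To obtain the Milliken property, we need to apply Observation 9 to continuum many models $L[z,y]$ at once. The next fact expresses the Mathias property of the forcing associated with Milliken's theorem. It is known (see [Yu] for a general treatment), and we include a proof after that of Theorem 2.

\textbf{Fact 10:} Let $B\in L[z]$ be a block sequence. There is $B^*\leq B$ such that:

a. Every $z$-definable set of block sequences has Borel intersection with $[B^*]$.

b. There are Borel functions $F_i:[B^*]\to2^\omega$ $(i<\omega)$ such that $2^\omega\cap L[z,y]\subseteq\{F_i(y):i<\omega\}$ for every $y\leq B^*$.

\textbf{Observation 11:} For each $i<\omega$, let $T_i$ be a Borel function on $[B]$ whose values are $k_i$-small trees for the space $X_{f_i}$. Then there is $C\leq B$ such that each of the trees $T_i^*=\bigcup\{T_i(y):y\leq C\}$ is small.

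\textbf{Proof:} We choose $B\geq C_0\geq C_1\geq\cdots$ by induction. We let $c_j$ be the first vector of $C_j$, and we require $C_{j+1}$ to begin above the support of $c_j$.

Suppose that $c_0,\dots,c_{j-1}$ have been chosen, and let $E_j$ be their span. A \emph{$j$-head} is a pair $(t,v)$, where $t$ is a possibly empty finite block sequence in $E_j$, and $v\in E_j$ is either zero or supported above $t$. There are at most $4^j$ of these. Indeed, a $j$-head is determined by saying which of four roles each $c_l$ with $l<j$ plays: it is unused, it is the first summand of a vector of $t$, it is a later summand of a vector of $t$, or it is a summand of $v$.

For a block sequence $y'=(y'_n:n<\omega)\leq B$ supported above $E_j$, let
\[
(t,v)*y'=t^\frown(v+y'_0,\ y'_1,\ y'_2,\dots).
\]
This is a member of $[B]$. For each $j$-head $(t,v)$ and each $i\leq j$, consider the function
\[
y'\longmapsto\{s\in T_i((t,v)*y'):|s|<4^{j+1}\}.
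\]
It is Borel. It takes only finitely many values, since $X_{f_i}$ is finitely branching. By finitely many applications of Milliken's theorem, we choose $C_j$ so that all these functions are constant on $[C_j]$.

Let $C=(c_j:j<\omega)$, and fix $y\leq C$ and $j$. Let $t$ be the longest initial segment of $y$ contained in $E_j$. The next vector of $y$ has the form $v+y'_0$, where $v\in E_j$ and $y'_0$ is a nonzero vector in the span of $\{c_l:l\geq j\}$. So $y=(t,v)*y'$ for a $j$-head $(t,v)$ and some $y'\leq C_j$.

It follows that if $i\leq j$ and $4^j\leq n<4^{j+1}$, then the $n$th level of $T_i(y)$ takes at most $4^j$ values as $y$ ranges over $[C]$. The number of nodes of $T_i^*$ of length $n$ is therefore at most
\[
4^j(n+2)^{k_i}\leq(n+2)^{k_i+1}.
\]
The finitely many levels below $4^i$ are finite, so $T_i^*$ is $k$-small for some $k$. $\square$

\textbf{Observation 12:} In $\NN$, every set of block sequences has the Milliken property.

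\textbf{Proof:} By Observation 5, such a set is defined by a formula $\psi(y)$ whose parameters are $\Gamma$, a real and ordinals. Let $B$ be a block sequence and let $p\in\PP$. By density, it suffices to find $q\leq p$ and $C\leq B$ such that $q$ decides $\psi(y)$ in the same way for all $y\leq C$.

Choose a real $z$ coding $p$, $B$ and the real parameter of $\psi$. Let $B^*$ and $(F_i:i<\omega)$ be as in Fact 10. The set
\[
\mathcal Y=\{y:\text{some }r\in\PP(p,z\oplus y)\text{ forces }\psi(y)\}
\]
is $z$-definable. By Fact 10(a) and Milliken's theorem, there is $B'\leq B^*$ with $[B']\subseteq\mathcal Y$ or $[B']\cap\mathcal Y=\emptyset$.

For $i,k<\omega$, let $T_{i,k}(y)$ be the tree coded by $F_i(y)$ if that real codes a $k$-small tree, and the empty tree otherwise. Apply Observation 11 to these Borel functions. We obtain $C\leq B'$ and small trees $T_{i,k}^*$ such that, for every $y\leq C$, every small tree in $L[z,y]$ is contained in some $T_{i,k}^*$. Let
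\[
q=(a_p,\ \mathcal T_p\cup\{T_{i,k}^*:i,k<\omega\}).
\]
Then $q\leq p$. Moreover, every extension of $q$ belongs to $\PP(p,z\oplus y)$ for every $y\leq C$.

\textbf{Case I ($[B']\cap\mathcal Y=\emptyset$):} For $y\leq C$, no extension of $q$ forces $\psi(y)$. Hence $q\Vdash\neg\psi(y)$.

\textbf{Case II ($[B']\subseteq\mathcal Y$):} For $y\leq C$, some member of $\PP(p,z\oplus y)$ forces the $(z\oplus y)$-statement $\psi(y)$. By Observation 9(a), no extension of $q$ forces its negation. Hence $q\Vdash\psi(y)$. $\square$

\textbf{Observation 13:} In $\NN$ there is no mad family of subspaces of $E$.

\textbf{Proof:} Suppose that $p$ forces that $\dot{\mathcal A}$, defined from $\dot\Gamma$, a real and ordinals, is such a family. By $\sigma$-closure, we may assume that there are distinct subspaces $(S_n:n<\omega)$ that $p$ forces to belong to $\dot{\mathcal A}$. Let $z$ code this sequence, $p$ and the real parameter. Let
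\[
\mathcal A_0=\{S\in L[z]:p^z\Vdash S\in\dot{\mathcal A}\}.
\]
This is an infinite almost disjoint family of subspaces, and it belongs to $L[z]$ by 2A(c)($\gamma$).

We first choose an ultrafilter in $L[z]$, as in [HwSh1]. Let $\mathcal K$ be the closed set of nonprincipal ultrafilters on $E$ that contain $\langle e_n:n\geq m\rangle$ for every $m$ and contain no coset of a member of $\mathcal A_0$. Given finitely many such cosets, any member of $\mathcal A_0$ other than the subspaces involved meets each of them in a finite set. It also meets every $\langle e_n:n\geq m\rangle$ in an infinite set. So $\mathcal K\neq\emptyset$ by compactness. The set $\mathcal K$ is closed under the operation
\[
D_1+D_2=\{A:\{v:v+A\in D_2\}\in D_1\},
\]
since the required sets are subspaces and the forbidden sets are permuted by translations. By the Ellis--Numakura lemma, there is $D\in\mathcal K$ with $D+D=D$. For $A\in D$, let $A^\star=\{v\in A:v+A\in D\}$. Then $A^\star\in D$, and $v+A^\star\in D$ for all $v\in A^\star$ (see [HiSt]).

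In $L[G]$, enumerate $D$ as $(A_m:m<\omega)$. We choose a block sequence $B=(b_n:n<\omega)$ such that $b_n\in v+A_m^\star$ whenever $m\leq n$ and $v\in\langle b_l:m\leq l<n\rangle$. This is possible because, inductively, each such $v$ is zero or belongs to $A_m^\star$. Consequently $\langle b_l:l\geq m\rangle\subseteq A_m\cup\{0\}$ for all $m$.

By maximality, there are $r\leq p^z$ and a subspace $S$ such that $r\Vdash S\in\dot{\mathcal A}$ and $S\cap\langle B\rangle$ is infinite. The span of each tail of $B$ has finite codimension in $\langle B\rangle$, so $S$ meets every member of $D$. It follows that $S\notin L[z]$. Otherwise $S\in\mathcal A_0$ by Observation 9(b), and then $E\setminus S\in D$.

Let $\mathcal Z$ be the set of codes of pairs $(r,S)$ such that $r\in\PP(p,z)$, $r\Vdash S\in\dot{\mathcal A}$, $S\notin L[z]$ and $S$ meets every member of $D$. It is nonempty and $z$-definable. Let $Q$ and $(\dot r,\dot S)$ be given by Observation 7. For $u\in Q$, let
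\[
Z_u=\{v\in E:\text{some }u'\leq u\text{ forces }v\in\dot S\}\in L[z].
\]
If $g$ is generic and $u\in g$, then $\dot S[g]\subseteq Z_u$. So $Z_u$ meets every member of $D$, which means that $Z_u\in D$. In particular, $Z_u\cap Z_{u'}$ is infinite for all $u,u'\in Q$.

Now let $g_0\times g_1$ be generic for $Q\times Q$. By density, $\dot S[g_0]\cap\dot S[g_1]$ is infinite. These two subspaces are distinct, since $L[z][g_0]\cap L[z][g_1]=L[z]$. By Observation 8, $\dot r[g_0]$ and $\dot r[g_1]$ have a common extension. It forces that both subspaces belong to $\dot{\mathcal A}$, a contradiction. $\square$

\textbf{Finishing the proof of Theorem 2:} We verify the five clauses in $\NN$.

a. The first assertion is Observation 12. Given $\mathcal X\subseteq[\omega]^\omega$ and an infinite $A$, apply it below $(e_n:n\in A)$ to the set of block sequences $y$ with $\{\min supp(y_n):n<\omega\}\in\mathcal X$. Let $C$ be homogeneous, and let $A'=\{\min supp(c_n):n<\omega\}$. Every infinite subset of $A'$ arises from a subsequence of $C$, so $A'$ is homogeneous for $\mathcal X$.

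b. By Observation 6(b) with $Y=2^\omega$, the set $\Gamma$ is neither meager nor null. In particular, it is uncountable. If it had the Baire property or were measurable, it would contain a perfect set. This is excluded by Observation 6(a).

c. For subspaces, this is Observation 13. For families on $\omega$, it follows from (a) and the theorem of [HLZ] quoted above.

d. Let $R$ consist of the pairs $(y,x)\in[\omega]^\omega\times\Gamma$ with $y=\{n:x(2n)=1\}$. By Observation 6(b), its domain is $[\omega]^\omega$. Suppose that $F$ uniformizes $R$ on $[A]^\omega$. Then $F$ is injective and takes values in $\Gamma$.

Using (a), choose infinite sets $A\supseteq A_0\supseteq A_1\supseteq\cdots$ with strictly increasing minima $m_n$, such that for every $s\subseteq\{m_0,\dots,m_{n-1}\}$ the value $F(s\cup y)(n)$ is the same for all $y\in[A_n]^\omega$. Then $F$ is continuous on $[\{m_n:n<\omega\}]^\omega$. It maps a Cantor subset of this space onto a perfect subset of $\Gamma$, contradicting Observation 6(a).

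e. Suppose that $p$ forces that some formula defines such an injection from $\dot\Gamma$, a real and ordinals. Let $z$ code $p$ and that real. As $L[z]$ has countably many reals, there are $\xi<\omega_1$, $x\notin L[z]$ and $r\leq p^z$ forcing that the value at $\xi$ is $x$. Fix $\xi$, and apply Observation 7 to the set of all such pairs $(r,x)$ with $r\in\PP(p,z)$. Two mutually generic filters give distinct values of $x$. By Observation 8, they also give compatible conditions, a contradiction.

Only Fact 10 remains to be proved. $\square$

\textbf{Proof of Fact 10:} For a finite block sequence $s$ and a block sequence $A$, let $A/s$ be the tail of $A$ consisting of the vectors supported above $s$. Let $[s,A]$ be the closed set of block sequences that consist of $s$ followed by vectors of $\langle A\rangle$. In $L[z]$, let $\mathbb M$ be the poset of pairs $(s,A)$ with $A=A/s$. Here $(t,C)\leq(s,A)$ iff $C\leq A$ and $t$ consists of $s$ followed by vectors of $\langle A\rangle$.

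For a dense open $\mathcal D\subseteq\mathbb M$ in $L[z]$, say that $(s,A)$ \emph{captures} $\mathcal D$ if every $y\in[s,A]$ has an initial segment $t$ extending $s$ with $(t,A/t)\in\mathcal D$. This asserts that a certain tree in $L[z]$ is well founded, so it is absolute between $L[z]$ and $L[G]$. It is preserved when $A$ is replaced by some $A'\leq A$ from $L[z]$.

\textbf{Subclaim 1:} In $L[z]$, for every $(s,A)$ and $\mathcal D$ there is $A'\leq A$ such that $(s,A')$ captures $\mathcal D$.

\textbf{Proof:} Choose $A\geq A_0\geq A_1\geq\cdots$, where $d_j$ is the first vector of $A_j$ and $A_{j+1}$ begins above $d_j$. At stage $j$ there are finitely many $t$ that consist of $s$ followed by vectors of $\langle d_l:l<j\rangle$. For each of them we arrange that either $(t,A_j)\in\mathcal D$ or there is no $C\leq A_j$ with $(t,C)\in\mathcal D$. Let $A^*=(d_j:j<\omega)$. By construction, if $(t,C)\leq(s,A^*)$ and $(t,C)\in\mathcal D$, then $(t,A^*/t)\in\mathcal D$.

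Let $O$ be the set of $y\leq A^*$ such that $s^\frown y$ has an initial segment $t$ extending $s$ with $(t,A^*/t)\in\mathcal D$. It is relatively open in $[A^*]$. By Milliken's theorem, there is $A'\leq A^*$ with $[A']\subseteq O$ or $[A']\cap O=\emptyset$. Some extension of $(s,A')$ lies in $\mathcal D$, so the second alternative is impossible. Thus $(s,A')$ captures $\mathcal D$. This proves Subclaim 1.

In $L[G]$, list the dense open subsets of $\mathbb M$ from $L[z]$ as $(\mathcal D_j:j<\omega)$. Choose $B=B_0\geq B_1\geq\cdots$, each in $L[z]$, where $b_j$ is the first vector of $B_j$ and $B_{j+1}$ begins above $b_j$. By Subclaim 1, we may require that $(t,B_{j+1})$ captures $\mathcal D_0,\dots,\mathcal D_j$ for every finite block sequence $t$ in $\langle b_0,\dots,b_j\rangle$. Let $B^*=(b_j:j<\omega)$.

\textbf{Subclaim 2:} For every $y\leq B^*$, the set $g_y=\{(s,A)\in\mathbb M:y\in[s,A]\}$ is an $L[z]$-generic filter.

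\textbf{Proof:} Given $i$, take an initial segment $t$ of $y$ whose last vector has highest summand $b_j$ with $j\geq i$. Then $y\in[t,B_{j+1}]$, so $g_y$ meets $\mathcal D_i$. It is clear that $g_y$ is upward closed.

To see that it is directed, let $(s,A)\in g_y$. Let $\mathcal D_{s,A}$ be the set of $(t,C)$ such that $|t|\geq|s|$ and either $C\leq A$ or $\langle C\rangle\cap\langle A\rangle=\{0\}$. This set is open. It is dense because an infinite intersection $\langle C\rangle\cap\langle A\rangle$ contains a block sequence, while a finite one becomes trivial on passing to a tail of $C$. Every member of $g_y\cap\mathcal D_{s,A}$ extends $(s,A)$. As $g_y$ meets the intersection of any two such dense open sets, it is directed. This proves Subclaim 2.

The sequence $y$ is the union of the stems in $g_y$, so $L[z][g_y]=L[z,y]$. Let $\mathcal X$ be $z$-definable. By 2A(c)($\gamma$) and the forcing theorem, there is a set $I\subseteq\mathbb M$ such that, for $y\leq B^*$, $y\in\mathcal X$ iff $g_y\cap I\neq\emptyset$. As $\mathbb M$ is countable in $L[G]$, this is a Borel condition on $y$, which proves (a). For (b), list the nice $\mathbb M$-names for reals in $L[z]$ as $(\dot x_i:i<\omega)$, and let $F_i(y)=\dot x_i[g_y]$. These functions are Borel for the same reason. $\square$

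We leave the following open.

\textbf{Question:} Assume $ZF+DC$ and that all sets have the Ramsey property. Can there be a mad family of subspaces of $E$? If all sets are also measurable, must they have the Baire property?

We end with one more separation. Write $f\to(2)$ if for every $Z\subseteq X_f$ there are two-element sets $H_n\subseteq f(n)$ such that $\prod_nH_n$ is contained in $Z$ or disjoint from it. Di Prisco and Todorcevic [DT] proved that, for suitable $f$, such $H_n$ exist whenever $Z$ is analytic. Brendle and Khomskii [BK] compared this relation with the Ramsey property on the second projective level.

\textbf{Theorem 14:} Relative to an inaccessible cardinal, it is consistent with $ZF+DC$ that all sets have the Milliken and Ramsey properties and that $f\to(2)$ fails for every $f$.

\textbf{Proof:} In $L[G]$, let $J$ be the set of pairs $j=(f,\xi)$, where $f$ is as in Definition 3 and $\xi<\omega_1$. Let $\PP^*$ be the countable support product over $J$ whose factor at $(f,\xi)$ is $\PP_f$. It is $\sigma$-closed and adds sets $\Gamma_j$ $(j\in J)$. By Observation 6, $\Gamma_{(f,\xi)}$ meets every product of two-element sets in $X_f$ and contains none. So it refutes $f\to(2)$.

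Let $\mathcal S=\{\Gamma_j:j\in J\}$, and form $L(\mathbb R,\mathcal S^\omega)$ in the extension. Each of its members is definable from $\mathcal S$, a sequence $(\Gamma_{j_n}:n<\omega)$, a real and ordinals. By $\sigma$-closure, $(j_n:n<\omega)\in L[G]$. The model satisfies $ZF+DC$ by the usual argument, since countably many members of $\mathbb R\times\mathcal S^\omega$ can be coded by one.

Let $\psi(y)$ have parameters of this kind, and let $p\in\PP^*$ and $B$ be given. Let $I$ consist of the support of $p$ and the indices $j_n$. Choose $z$ coding $p$, $B$, $(j_n:n<\omega)$, an enumeration of $I$ and the real parameter. For each $y$, let $\PP^*_y$ be the set of $r\leq p$ such that $r(j)\in\PP(p(j),z\oplus y)$ for every $j\in I$.

We claim that no two members of $\PP^*_y$ decide $\psi(y)$ in opposite ways. Otherwise, Observations 7 and 8 give two such members $r_0,r_1$ whose restrictions to $I$ are compatible. Supports are countable and each factor occurs $\omega_1$ times. So there is a permutation of $J$ that preserves first coordinates, fixes $I$ pointwise and moves the rest of the support of $r_1$ off the support of $r_0$. The induced automorphism fixes the canonical names for all parameters of $\psi(y)$. It sends $r_1$ to a condition compatible with $r_0$, a contradiction.

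The set of $y$ for which some member of $\PP^*_y$ forces $\psi(y)$ is $z$-definable. Use Fact 10 and Milliken's theorem to find $B'\leq B^*\leq B$ homogeneous for it. Apply Observation 11 below $B'$ to the functions $T_{i,k}$ from the proof of Observation 12, for all the countably many spaces $X_f$ occurring in $I$ at once. This gives $C\leq B'$ and countably many covering trees for each $j\in I$. Add these trees to $p(j)$ for each $j\in I$, and call the resulting condition $q$.

Every extension of $q$ lies in $\PP^*_y$ for every $y\leq C$. By the claim and the choice of $B'$, $q$ decides $\psi(y)$ in the same way for all $y\leq C$. This gives the Milliken property, and the Ramsey property follows as in Theorem 2(a). $\square$

\textbf{\large References}

[BK] J\"org Brendle and Yurii Khomskii, Polarized partitions on the second level of the projective hierarchy, Ann. Pure Appl. Logic \textbf{163} (2012), 1345--1357

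[DT] Carlos Di Prisco and Stevo Todorcevic, Souslin partitions of products of finite sets, Adv. Math. \textbf{176} (2003), 145--173

[HiSt] Neil Hindman and Dona Strauss, Algebra in the Stone--\v Cech compactification, de Gruyter, 1998

[HLZ] Jialiang He, Jintao Luo and Shuguo Zhang, Ramsey property and pathological sets: almost disjointness, independence and other maximal objects, arXiv:2604.26570

[HwSh1] Haim Horowitz and Saharon Shelah, On the definability of mad families of vector spaces, arXiv:1811.03753

[HwSh2] Haim Horowitz and Saharon Shelah, Mad families and non-meager filters, arXiv:1701.02806

[HwSh3] Haim Horowitz and Saharon Shelah, Madness and regularity properties, arXiv:1704.08327

[JuSh] Jaime Ihoda (Haim Judah) and Saharon Shelah, $\Delta^1_2$-sets of reals, Ann. Pure Appl. Logic \textbf{42} (1989), 207--223

[La] Giorgio Laguzzi, On the separation of regularity properties of the reals, Arch. Math. Logic \textbf{53} (2014), 731--747

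[LZ] Paul Larson and Jind\v rich Zapletal, Geometric set theory, Mathematical Surveys and Monographs 248, Amer. Math. Soc., 2020

[Ma] A. R. D. Mathias, Happy families, Ann. Math. Logic \textbf{12} (1977), 59--111

[Mi] Keith Milliken, Ramsey's theorem with sums or unions, J. Combin. Theory Ser. A \textbf{18} (1975), 276--290

[Sh1] Saharon Shelah, Can you take Solovay's inaccessible away?, Israel J. Math. \textbf{48} (1984), 1--47

[Sh2] Saharon Shelah, On measure and category, Israel J. Math. \textbf{52} (1985), 110--114

[So] Robert Solovay, A model of set-theory in which every set of reals is Lebesgue measurable, Ann. of Math. \textbf{92} (1970), 1--56

[ST] David Schrittesser and Asger T\"ornquist, The Ramsey property implies no mad families, Proc. Natl. Acad. Sci. USA \textbf{116} (2019), 18883--18887

[To] Stevo Todorcevic, Introduction to Ramsey spaces, Annals of Mathematics Studies 174, Princeton University Press, 2010

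[Yu] Clement Yung, Every subset of a topological Ramsey space is Ramsey in the Solovay model, arXiv:2609.11866

\end{document}
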